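# Minimal hypersurfaces asymptotic to two hyperplanes and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a properly embedded minimal hypersurface in $\mathbb R^{n+1}$ whose blowdown is a pair of hyperplanes, distinct or not, is reflection symmetric and consists of two graphs over its mirror. This holds in every dimension, with no assumption on the topology, the curvature or the rate of convergence. Singularities are allowed, and smoothness away from the mirror is part of the conclusion. The case $n=2$ is contained in Bi's recent proof of the Scherk uniqueness conjecture. As an application, we show that doublings of the equator of $S^n$ with at most twice its area are reflection symmetric.

The main difficulty for $n\ge3$ is that the sheets can be joined by possibly singular necks at all scales, so that no fine asymptotic expansion is available. We therefore move spheres instead of planes, and prove a scale invariant version of the Hopf lemma without smoothness of Choi–Haslhofer–Hershkovits–White.

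## 1. Introduction

Let $M\subset\mathbb R^{n+1}$ be a minimal hypersurface with Euclidean area growth, where $n\geq 2$. By the monotonicity formula, every subsequential limit of $R^{-1}M$ as $R\to\infty$ is a cone, called a *blowdown* of $M$. If a blowdown is a hyperplane of multiplicity one, then $M$ is flat. The next case is a sum of two hyperplanes, which up to rotation is
$$\mathcal C_a=|\{x_{n+1}=ax_1\}|+|\{x_{n+1}=-ax_1\}|,\qquad a\ge0 .$$
The catenoid has blowdown $\mathcal C_0$, and Scherk's singly periodic surfaces have blowdown $\mathcal C_a$ with $a>0$.

Schoen [Sc] used Alexandrov's moving plane method to characterize the catenoid, in all dimensions, among minimal hypersurfaces with two ends that are regular at infinity. His theorem was extended to singular settings in [HHW, BM]. Meeks conjectured that in $\mathbb R^3$ the area growth alone gives a classification. This was proved by Meeks–Wolf [MW] for surfaces with infinite symmetry group, and recently in full.

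**Theorem 1.1** (Bi [Bi]). *A connected properly embedded minimal surface in $\mathbb R^3$ with density two at infinity is a catenoid or a singly periodic Scherk surface.*

For $n\ge3$ there are many more examples, such as Pacard's multiply periodic hypersurfaces [Pa] and products of lower dimensional examples with Euclidean factors. They all have a reflection symmetry. The goal of this paper is to show that the blowdown forces this symmetry.

### 1.1. Asymptotically biplanar hypersurfaces

We allow the singularities considered in [CHHW, HHW].

**Definition 1.2** (tame). A *tame minimal hypersurface* is the support of a stationary integral $n$-varifold in $\mathbb R^{n+1}$ all of whose tangent cones are smooth with multiplicity one outside a set of $\mathcal H^{n-1}$-measure zero.

Every smooth properly embedded minimal hypersurface is tame. We call $M$ a *symmetric bigraph* over a hyperplane $L$ if it is invariant under reflection in $L$, and its part in each open halfspace bounded by $L$ is the graph of a smooth function on an open subset of $L$.

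**Theorem 1.3** (reflection symmetry). *Let $M\subset\mathbb R^{n+1}$ be a tame minimal hypersurface whose blowdowns are all congruent to $\mathcal C_a$.*

1. *If $a=0$, then $M$ is a symmetric bigraph over a hyperplane $L$. Its blowdown is unique and parallel to $L$.*
2. *If $a>0$, then $M$ is a symmetric bigraph over each of two orthogonal hyperplanes. In particular, $M$ is smooth outside their intersection.*

We do not assume that the blowdown is unique. We do, however, make an assumption on all blowdowns, and we do not classify the resulting bigraphs.

### 1.2. Moving sphere method without assuming smoothness

Bi first derives fine asymptotics from a polynomial decay of the density deficit, and then moves planes. This route meets an obstacle for $n\geq3$. The cones over Lawson's surfaces $\xi_{g,1}$ [La], and over doublings of the equator [Ka, KKMS], include sequences with density less than two that converge to pairs of hyperplanes. Hence the deficit can be small and constant over arbitrarily many scales. Moreover, the necks can be modeled on unknown singular cones.

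Our starting point is the idea of [CHHW] that one need not understand such regions before reflecting. At a contact point, the gap between $M$ and its mirror image yields a positive Jacobi field in a halfspace, and this can be compared with the distance to the mirror.

We apply this idea to inversions in spheres, whose caps are compact. A sphere of radius $\rho$ that can be moved no further has a contact point $q$. Theorem 4.6 (quantitative Hopf lemma) says that $M$ is then symmetric up to an error $Cr^2/\rho$ on a definite fraction of *every* ball $B_r(q)$ with $r\ll\rho$. The constants depend only on $n$.

### 1.3. Applications

Our proof only uses closeness to $\mathcal C_a$ at large scales, so it also applies to cones.

**Theorem 1.4** (doublings of the equator). *For $n\ge3$ there is an $\eta>0$ with the following significance. Let $\Sigma\subset S^n$ be a closed embedded minimal hypersurface with $|\Sigma|\le2|S^{n-1}|$. If $\Sigma$ is $\eta$-close as a varifold to a sum of two equators, possibly equal, then $\Sigma$ is invariant under reflection in an equator.*

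In the constructions of [Ka, KKMS] such a symmetry is imposed from the outset.

**Corollary 1.5** (surfaces of small area). *Every closed embedded minimal surface in $S^3$ with area at most $8\pi$ and sufficiently large genus is invariant under reflection in a great sphere.*

### 1.4. Outline of the proofs

Section 2 collects preliminaries. In Section 3, we bound the growth of the height over a hyperplane, using the monotonicity formula in the manner of Hardt–Simon [HS].

In Section 4, we prove the quantitative Hopf lemma. Moving spheres go back to [LZ, Mc], among others. Differential inequalities for the distance between minimal hypersurfaces appear in [Il, CM]. A product of the height with a function of such a distance is used in [CG], following [NZ]. In our situation the inverted hypersurface is not minimal. However, its mean curvature is proportional to its velocity under dilation, so the error can be integrated out.

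In Section 5, we prove a symmetry improvement theorem, which plays the role of the neck improvement theorem of Brendle–Choi [BC]. By a viscosity argument in the spirit of Savin [Sa], the midpoints of the chords of $M$ converge after normalization to a harmonic function.

In Section 6, we iterate this improvement and deduce the results above.

## 2. Preliminaries and notation

We write $x=(x',x_{n+1})$, denote balls in $\mathbb R^n$ by $D_r$, and write $|S|=\mathcal H^n(S)$. From now on, $M$ and $M_j$ are tame minimal hypersurfaces satisfying
$$|M\cap B_r(x)|\le2\omega_nr^n\quad\text{for all }x\text{ and }r.\tag{2.1}$$
In Theorem 1.3 this holds by monotonicity. Tameness implies that the multiplicity is one almost everywhere and, by dimension reduction, that $\mathcal H^{n-1}(\operatorname{sing}M)=0$. We freely use Allard's compactness and regularity theorems [Si].

For an $n$-plane $S$ let $\Delta_Sg=\operatorname{tr}_SD^2g$. Suppose that $g\ge0$ is locally semiconvex near $M$, that $F\ge0$ is continuous, and that $\Delta_Sg\ge-F$ almost everywhere for every $S$. Mollifying $g$, we obtain from the first variation and monotonicity formulas that
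$$\int_Mg\,\Delta_M\varphi\ge-\int_MF\varphi,\qquad g(x)\le\frac1{\omega_nr^n}\int_{M\cap B_r(x)}g+r^2\sup_{M\cap B_r(x)}F\tag{2.2}$$
for test functions $\varphi\ge0$ and points $x\in M$.

**Theorem 2.1** (Lipschitz approximation; [Al, Cor. 3.11], see also [Wi, Thm. 5.1]). *Suppose $M$ is sufficiently close to $\mathcal C_0$ in $B_1$, and that $H=\sup_{M\cap B_1}|x_{n+1}|$ is sufficiently small. Then there are $1$-Lipschitz functions $u^-\le u^+$ on $D_{1/2}$ and a set $\Gamma\subset D_{1/2}$ over which $M\cap B_1$ is the sum of their graphs. The measure of $D_{1/2}\setminus\Gamma$, the area of $M\cap B_1$ over this set, and $\int|\nabla u^\pm|^2$ are all at most $CH^2$.*

**Theorem 2.2** (cones in a halfspace; [CHHW, Sec. 3]). *Let $\Sigma,\Sigma'$ be nonplanar stationary cones that are smooth with multiplicity one outside $\mathcal H^{n-1}$-null sets. Let $\mathbb H$ be an open halfspace with $0\in\partial\mathbb H$.*

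1. *The set $\operatorname{reg}\Sigma\cap\mathbb H$ is nonempty and connected.*
2. *If $\Sigma\ne\Sigma'$, then their regular parts intersect transversely at some point of $\mathbb H$.*
3. *No positive Jacobi field $f$ on $\operatorname{reg}\Sigma\cap\mathbb H$ satisfies $\sup_{0<s\le1}f(sx_0)/s<\infty$ at some point $x_0$.*

Indeed, stationary cones are shrinkers, so (1) and (2) are the second Bernstein-type theorem of [CHHW] and its corollaries. In (3), the function $e^{\tau/2}f(e^{-\tau/2}x)$ would be a positive solution of the linearized renormalized flow that stays bounded at $x_0$. By the stability lemma and the first Bernstein-type theorem of [CHHW], $\Sigma$ would be flat.

**Remark 2.3** (two points on a ray). Suppose $M_j$ converges near $x$ to a plane of multiplicity two, and the rays from points $Y_j$ are uniformly transverse to this plane near $x$. Then $M_j$ contains two distinct points that lie on a common ray from $Y_j$ and converge to $x$. Otherwise the projection along the rays would be injective near $x$, and the area formula would give multiplicity at most one.

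## 3. Coarse properties

In this section, we record two consequences of (2.1).

**Lemma 3.1** (height growth). *Let $L$ be a hyperplane, let $x\in L$ satisfy $\operatorname{dist}(x,M)\le r/100$, and set $H(s)=\sup_{M\cap B_s(x)}\operatorname{dist}(\cdot,L)$. Then either $M\cap B_{r/4}(x)$ is a smooth graph over $L$ with slope at most $1/10$, or*
$$H(R)\le C(R/r)^{9/8}H(r)\quad\text{for all }R\ge r.$$

*Proof.* Assume $x=0$, $r=1$ and $L=\{x_{n+1}=0\}$. Since $H(R)\le R$, we can assume that $H=H(1)$ is small. Then $M$ is close in $B_1$ to $L$ with multiplicity one or two. In the first case Allard's theorem applies. In the second case, Theorem 2.1 gives $|M\cap B_{1/4}|\ge2\omega_n4^{-n}-CH^2$. By (2.1) and the monotonicity formula,
$$\int_{M\setminus B_{1/4}}\frac{|x^\perp|^2}{|x|^{n+2}}\le CH^2.\tag{3.1}$$

Let $F=x_{n+1}^2/|x|^2$ and $E(s)=\int_{M\cap(B_{2s}\setminus B_s)}F|x|^{-n}$. Since $x\cdot DF=0$, the first variation formula for the vector field $F\varphi(|x|)x/|x|^n$ reads
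$$\int_MF\varphi'\frac{|x^\top|^2}{|x|^{n+1}}=\int_M\varphi\Big(\frac{DF\cdot x^\perp}{|x|^n}-nF\frac{|x^\perp|^2}{|x|^{n+2}}\Big).$$
Take $\varphi$ piecewise linear in $\log|x|$, rising from $0$ to $1$ on $[\frac14,\frac12]$ and falling to $0$ on $[R,2R]$. Using (3.1) and $|DF|\le2F^{1/2}/|x|$, we get
$$E(R)\le CH^2+CH\Big(\log(4R)\sup_{1/4\le s\le R}E(s)\Big)^{1/2}\qquad(R\geq 1/2).$$
Hence $E(R)\le CH^2\log(4R)$. Applying (2.2) to $x_{n+1}^2$ gives $H(R)^2\le CH^2R^2\log(4R)$. This proves the lemma. ∎

**Proposition 3.2** (flat limits). *Suppose $M_j\to\mathcal C_0$, and let $h_j\to0$ satisfy $h_j\ge\sup_{M_j\cap B_1}|x_{n+1}|$. Along a subsequence, there are sets $\Gamma_j\subset\mathbb R^n$, functions $u_j^-\le u_j^+$, and locally bounded functions $u^\pm$, such that the following holds on compact sets.*

1. *We have $|x_{n+1}|\le Ch_j$ on $M_j$. The measure of the complement of $\Gamma_j$, and the area of $M_j$ over it, tend to zero. Over $\Gamma_j$, $M_j$ is the sum of the graphs of $u_j^\pm$, and $u_j^\pm/h_j-u^\pm\to0$ uniformly there.*
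2. *If $y_j\in\Gamma_j$ and $u_j^\pm(y_j)/h_j\to t^\pm$, then $h_j^{-1}(M_j-(y_j,0))$ converges to the sum of the horizontal planes at heights $t^\pm$.*
3. *The function $u^++u^-$ is harmonic, and $(u^+)_++(u^-)_+$ is subharmonic.*
4. *If $h_j\le C\sup_{M_j\cap B_2}|x_{n+1}|$, then $(u^+,u^-)\ne(0,0)$ almost everywhere.*

*Proof.* The height bound follows from Lemma 3.1. The rest of (1) follows from Theorem 2.1 on larger and larger balls, together with the theorems of Rellich and Egorov.

Consider the three error quantities of Theorem 2.1, restricted to $D_{Ah_j}(y)$ and divided by $h_j^n$. By Fubini, their integrals in $y$ over a compact set are $O(A^nh_j^2)$. Removing a set of small measure from $\Gamma_j$, and letting $A\to\infty$ slowly, we obtain (2).

For (3), test the harmonicity of $x_{n+1}$ and the subharmonicity of $(x_{n+1})_+$ on $M_j$ with functions of $x'$, divide by $h_j$, and pass to the limit.

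For (4), let $v=|u^+|+|u^-|$. On every disc $D$, Lemma 3.1 and (2.2) give
$$0<\operatorname*{ess\,sup}_Dv\le\frac C{|D|}\int_Dv ,$$
where $C=C(n)$. Thus $\{v=0\}$ has no density points. ∎

## 4. New tools for the moving sphere method

### 4.1. Admissible balls

**Definition 4.1** (admissible). A ball $B=B_\rho(Y)$ with $Y\notin M$ is *admissible* if

1. every point of $M\cap B$ is regular, and $M$ is transverse there to the ray from $Y$;
2. any two distinct points $p,q\in M$ on a common ray from $Y$ satisfy $|p-Y|\,|q-Y|\ge\rho^2$.

The largest admissible ball with a given center is called *critical*. It exists as soon as some concentric ball is not admissible. We denote the inversion in $\partial B$ by $I$.

**Lemma 4.2** (contact points). *If $B$ is critical, then there is a point $q\in M$, called a contact point, such that*

- (a) *$q\notin\bar B$ and $I(q)\in M$, or*
- (b) *$q\in\partial B$ is regular and $M$ is tangent at $q$ to the ray from $Y$, or*
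- (c) *$q\in\partial B$ is singular.*

*Proof.* If (b) and (c) do not occur, then condition (1) holds for a slightly larger ball. Hence there are pairs $(p_j,q_j)$ violating condition (2) for radii $\rho_j\downarrow\rho$. They are bounded, since $Y\notin M$. By transversality their subsequential limits are distinct, which gives (a). ∎

Let $B$ be admissible. Each ray from $Y$ meets $M\cap B$ at most once, and does so transversely. Hence $N=I(M\cap B)$ is a smooth radial graph with boundary in $\partial B$. Let $\Omega$ be the union of $\bar B$ and all segments from $Y$ to $N$. This is a compact star-shaped set with $\partial\Omega\setminus\bar B=N$. By condition (2), $M\setminus B$ does not meet the interior of $\Omega$. We set
$$z(x)=|x-Y|-\rho,\qquad d(x)=\operatorname{dist}(x,\Omega),\qquad d_t(x)=\operatorname{dist}\big(x,\,Y+e^{-t/\rho}(\Omega-Y)\big).$$
Then $d_t$ is nondecreasing in $t$, and it is positive on $M\setminus B$ for $t>0$.

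### 4.2. An almost subharmonic function

Fix $\gamma=\frac1{2n}$. Given $\lambda,\mu>0$, let $\xi=(z_+)^{4/3}$ and
$$G_t=\big(\xi-\xi^{1-\gamma}(d_t/\lambda)^\gamma\big)_+,\qquad G=\frac1\mu\int_\mu^{2\mu}G_t\,dt.\tag{4.1}$$
Thus $0\le G\le\xi$, and $d<\lambda z^{4/3}$ wherever $G>0$.

**Proposition 4.3** (subharmonicity). *There is a constant $c_1=c_1(n)\in(0,\frac12)$ with the following significance. In the region $\{\lambda z_+^{1/3}<c_1\}$, the function $G$ is locally semiconvex near $M$, and for every $n$-plane $S$ it satisfies there, almost everywhere,*
$$\Delta_SG\ge-\frac{2n}{\rho\mu}\,(G_\mu-G_{2\mu}).$$

*Proof.* Let $Y=0$ and $t\in[\mu,2\mu]$. The function $G_t$ vanishes near $M\cap\bar B$. Near $M\setminus\bar B$ the function $d_t$ is positive and locally semiconcave, uniformly in $t$. This gives the semiconvexity.

Consider a point $x$ with $G_t(x)>0$ at which $d_t$ is twice differentiable. Since $d_t<c_1z$, the nearest point $y$ lies on $e^{-t/\rho}N$ and satisfies $|y|>\rho$. Let $e=(x-y)/d_t$, and let $k_i$ be the principal curvatures at $y$ with respect to $e$. Since $e^{-t/\rho}N$ is the inversion of a minimal hypersurface,
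$$0\le-\sum_ik_i=\frac{2n\,y\cdot e}{|y|^2}\le\frac{2n}\rho\,\partial_td_t.\tag{4.2}$$

The numbers $b_i=1-d_tk_i$ are positive. The matrix $d_tD^2d_t$ is bounded above by the one with eigenvalues $1-1/b_i$ in the principal directions and $0$ in the direction $e$. Let $\nu_i$ be the components of the unit normal of $S$ in the principal directions, so that $\sum\nu_i^2=|\nabla^Sd_t|^2$. Let $s_i=(1-\nu_i^2)^{1/2}$, and let $\bar s\le1$ be their mean. Since $s_i^2/b_i\ge2\bar ss_i-\bar s^2b_i$, we have
$$d_t\Delta_Sd_t\le\sum_is_i^2\Big(1-\frac1{b_i}\Big)\le\sum_i(s_i-\bar s)^2-\bar s^2d_t\sum_ik_i.$$
As $0\le1-s_i\le\nu_i^2$, the first sum on the right is at most $(1-\frac1n)\sum\nu_i^4$. Together with (4.2), this yields
$$\Delta_Sd_t\le\frac{2n}\rho\partial_td_t+\Big(1-\frac1n\Big)\frac{|\nabla^Sd_t|^4}{d_t}.\tag{4.3}$$

Now put $T=(d_t/\lambda\xi)^\gamma<1$, $v=\nabla^S\xi/\xi$ and $w=\nabla^Sd_t/d_t$. Then
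$$\Delta_SG_t=\big(1-(1-\gamma)T\big)\Delta_S\xi+\gamma\xi T\Big((1-\gamma)|v-w|^2-\frac{\Delta_Sd_t}{d_t}\Big).$$
Since $z$ is convex, $\Delta_S\xi\ge\frac14\xi|v|^2$. We also have
$$(1-\gamma)|v-w|^2-\big(1-\tfrac1n\big)d_t^2|w|^4\ge-Cc_1^2|v|^2.$$
Indeed, if $|w|\ge4n|v|$, the left side is nonnegative because $d_t|w|\le1$. Otherwise we use $d_t|v|\le\frac43c_1$.

For $c_1$ small, these inequalities and (4.3) give $\Delta_SG_t\ge\frac{2n}\rho\partial_tG_t$. This also holds almost everywhere on $\{G_t=0\}$. Integrating in $t$ proves the proposition. ∎

### 4.3. Quantitative Hopf lemma

Given an admissible ball and a point $q\in M$, we set
$$h(r)=\sup_{M\cap B_r(q)}|z|.$$

**Lemma 4.4** (nonconcentration). *For every $c_0>0$ there is a $\sigma=\sigma(n,c_0)\in(0,\frac12)$ with the following significance. If $h(r)\ge r^2/(\sigma\rho)$, then*
$$S=\{x\in M\cap B_r(q):0<z\le\sigma h(r),\ d\le z/2\}$$
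*satisfies $|S|\le c_0r^n$.*

*Proof.* Suppose towards a contradiction that there are counterexamples with $r=1$ and $\sigma_j\to0$. Since $S_j\ne\emptyset$, the numbers $h_j=h_j(1)$ are bounded. Thus $\rho_j\to\infty$, and in suitable coordinates $z=-x_{n+1}+o(h_j)$ on compact sets.

If $x\in S_j$, then inverting its nearest point on $N$ gives a point $p\in M_j\cap B_{4z(x)}(x)$ such that $p-x$ has slope at least one. Hence
$$M_j\cap B_{4z(x)}(x)\text{ is not a horizontal graph of small slope.}\tag{4.4}$$

Pass to a limit varifold $V$. The sets $S_j$ accumulate on a subset of $\{x_{n+1}=0\}$ of positive $\|V\|$-measure. At some point of this subset, $V$ has a horizontal tangent plane. By (4.4) and Allard's theorem its multiplicity is two. By (2.1) and the equality case of monotonicity, $V=\mathcal C_0$. In particular, $h_j\to0$.

By Proposition 3.2 (flat limits), items (1) and (4), there are points $x_j\in S_j$ over $\Gamma_j$ with $\max_\pm|u_j^\pm(x_j')|\ge ch_j$. One of the two planes in item (2) is then at height zero, and the other is not. Hence $M_j$ is a graph of small slope in $B_{c'h_j}(x_j)$. Since $z(x_j)=o(h_j)$, this contradicts (4.4). ∎

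At singular points, the following lemma is proved by the Jacobi field argument of [CHHW].

**Lemma 4.5** (initial decay). *If $q$ is a contact point, then there are $r_k\to0$ and $x_k\in M\cap B_{r_k}(q)$ with $z(x_k)\ge\frac12h(r_k)$ and $d(x_k)=o(r_k^{7/4})$.*

*Proof.* In case (a), take $x_k=q$. In case (b), take a smooth curve in $M$ tangent to the ray at $q$. It is tangent to its own inversion, so $d=O(r^2)$ along its outer half.

In case (c), translate $q$ to the origin, and let $\mathbb H$ be the blowup of the exterior of $B$. Every tangent cone $\Sigma$ at $q$ is nonplanar, and the corresponding blowup of $N$ is the part of the mirror image of $\Sigma$ in $\mathbb H$. Since $M$ does not cross $N$, Theorem 2.2 shows that $\Sigma$ equals its mirror image.

For $\delta>0$, let $\omega(r)$ be the supremum of $d(x)/r$ over all $x\in M\cap B_r$ that satisfy $z(x)\ge\frac12h(r)$ and have regularity scale at least $\delta r$. The tangent cones form a compact family. Thus we can fix $\delta$ such that each of them has a point $x_0$ satisfying the corresponding conditions strictly for $r=1$. By the symmetry of the tangent cones, $\omega(r)\to0$ as $r\to0$.

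If the lemma fails, then $\omega(r)\ge cr^{3/4}$ for small $r$. Choose $r_k\to0$ with $\omega(r)\le2\omega(r_k)$ for all $r\le r_k$, such that $r_k^{-1}M\to\Sigma$. Over compact subsets of the connected set $\operatorname{reg}\Sigma\cap\mathbb H$, the hypersurfaces $r_k^{-1}M$ and $r_k^{-1}N$ are ordered graphs. Their mean curvatures differ by $O(r_k)=o(\omega(r_k))$.

By the Harnack inequality, the difference of the graphs divided by $\omega(r_k)$ subconverges to a positive Jacobi field $f$. By the choice of $r_k$, we have $f(sx_0)\le Cs$ for $s\le1$. This contradicts Theorem 2.2. ∎

**Theorem 4.6** (quantitative Hopf lemma). *There are constants $c,C>0$, depending only on $n$, with the following significance. Let $q$ be a contact point of a critical ball of radius $\rho$, and suppose that $z(q)\le c\rho$ and $0<r\le c\rho$. Then either $h(r)\le Cr^2/\rho$, or*
$$\Big|\Big\{x\in M\cap B_r(q):\ z\ge\frac{r^2}\rho,\ \ d\le\min\Big(\frac{Cr^2}\rho,\frac z2\Big)\Big\}\Big|\ge cr^n.$$

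*Proof.* We first claim that for $0<r\le R\le\rho/4$,
$$h(R)\le C(R/r)^{9/8}\big(h(r)+r^2/\rho\big)+CR^2/\rho.\tag{4.5}$$
If $r\le200z(q)$, this follows from $h(R)\le z(q)+R$. Otherwise, apply Lemma 3.1 (height growth) with radius $r/2$ to the tangent plane of $\partial B$ at the point nearest to $q$. The graphical alternative is incompatible with each type of contact, and (4.5) follows.

Scale so that the radius in the statement is $1$, and let $\kappa=1/\rho$. We will choose $c_0,\sigma,A,A_1,\Lambda$ in this order, with $A$ a power of two, and finally the constant $c$ of the theorem. All balls below are centered at $q$.

Assume $h(1)>\Lambda\kappa$. For $\Lambda$ large, (4.5) gives
$$h(r)\ge C^{-1}\Lambda\kappa r^{9/8},\qquad h(s)\le C(s/r)^{9/8}h(r)\qquad(r\le1,\ r\le s\le2A^2r),\tag{4.6}$$
where $C=C(n)$. Call $r$ *good* if some $x\in M\cap B_r$ satisfies
$$z(x)\ge\sigma h(r),\qquad d(x)\le\mu:=A_1\kappa r^{7/4}.$$
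By Lemma 4.5 (initial decay) there are arbitrarily small good radii.

Let $r\le\frac12$ be good, and define $G$ by (4.1) with $\lambda=10\mu z(x)^{-4/3}$. By (4.6),
$$\lambda z_+^{1/3}\le C(\sigma,A)A_1/\Lambda<c_1\quad\text{on }M\cap B_{2A^2r},$$
so Proposition 4.3 (subharmonicity) applies. Let $b(s)=\sup_{M\cap B_s}G$. Since $d_t(x)\le d(x)+2t\le5\mu$ for $t\le2\mu$, we have
$$b(r)\ge(1-2^{-\gamma})(\sigma h(r))^{4/3},\qquad b(s)\le h(s)^{4/3}\le C\sigma^{-4/3}(s/r)^{3/2}b(r).\tag{4.7}$$

Let $S=M\cap\{G\ge b(r)/8\}$. For $r\le s\le A^2r$, apply (2.2) on balls of radius $s$ centered in $M\cap B_s$. The complement of $S$ contributes at most $b(r)/4$. The error term is at most $2ns^2h(2s)^{4/3}/(A_1r^2)$, which is below $b(r)/4$ for $A_1$ large. Hence
$$b(s)\le Cs^{-n}|S\cap B_{2s}|\,b(2s)\qquad(r\le s\le A^2r).\tag{4.8}$$
Moreover, for $r\le s\le2A^2r$, every point of $S\cap B_s$ satisfies
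$$d\le z/2,\qquad z\ge C^{-1}\sigma h(r),\qquad d\le C\sigma^{-4/3}(s/r)^{3/2}\mu.\tag{4.9}$$

Choose $A$ with $A^{1/4}\ge C\sigma^{-4/3}$. Then (4.7) gives $b(A^2r)\le A^4b(Ar)$, so $b(2s)\le16b(s)$ for some $s\in[Ar,A^2r/2]$. By (4.8),
$$|S\cap B_{2s}|>c_0(2s)^n,$$
where $c_0$ depends only on $n$. Let $\sigma$ be given by Lemma 4.4 (nonconcentration) for this $c_0$. Its hypothesis holds at radius $2s$ by (4.6). Hence some point of $S\cap B_{2s}$ has $z>\sigma h(2s)$. By (4.9) this point has $d\le(2s/r)^{7/4}\mu$, so the radius $2s$ is good.

Iterating, we find a good radius $r\in[\frac12A^{-2},\frac12]$. Then (4.7) and (4.8) with $s=\frac12$ give $|S\cap B_1|\ge c$. By (4.6) and (4.9), the points of $S\cap B_1$ satisfy the asserted inequalities. This proves the theorem. ∎

## 5. Symmetry improvement

### 5.1. Approximate symmetry

Fix $a\ge0$. Fix $\beta\in(0,\frac1{10})$ such that all unit vectors within distance $4\beta$ of $e_{n+1}$ are transverse to both planes of $\mathcal C_a$.

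**Definition 5.1** (biplanar and symmetric). We call $M$ *$\eta$-biplanar* if there is a continuous path $O:[1,\infty)\to O(n+1)$ such that $R^{-1}O(R)^{-1}M$ is $\eta$-close to $\mathcal C_a$, as a varifold in $B_2$, for all $R\ge1$. We write $e(R)=O(R)e_{n+1}$.

Let $L$ be a hyperplane with unit normal $e$, and let $o$ be its point nearest to the origin. We call $M$ *$(\varepsilon,R)$-symmetric about $L$* if $|o|\le R$, $|e-e(R)|\le\beta$, and the two balls with centers $o\pm\varepsilon^{-1}Re$ and radius $(\varepsilon^{-1}-\varepsilon)R$ are admissible.

The identity component of the symmetry group of $\mathcal C_a$ fixes $e_{n+1}$. Hence $e(R)$ varies slowly: its oscillation over any fixed number of dyadic scales tends to zero with $\eta$.

**Lemma 5.2** (large scale contact). *Suppose $M_j\to\mathcal C_a$. Let $B_{\rho_j}(Y_j)$ be critical balls with contact points $q_j$, where $Y_j\to e_{n+1}$ and $\rho_j\to\rho\le1$. Then $\rho=1$ and $q_j\to0$.*

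*Proof.* Along a subsequence, $q_j$ and $I_j(q_j)$ converge to points $q,p$ of $\mathcal C_a$ on a common ray $e_{n+1}+tv$, where $|v|=1$. They cannot coincide at a point of density one, since near such a point $M_j$ is a single smooth sheet transverse to the rays. Hence they are the intersections of the ray with the two planes, and
$$\rho^2=|p-e_{n+1}|\,|q-e_{n+1}|=(v_{n+1}^2-a^2v_1^2)^{-1}\ge1.$$
Equality forces $v=-e_{n+1}$. ∎

**Lemma 5.3** (alignment). *Let $M_j$ be $\eta_j$-biplanar and $(\varepsilon_j,1)$-symmetric about $L_j$, where $\eta_j,\varepsilon_j\to0$. Then $o_j\to0$. Moreover, the normals $\nu_j$ of $L_j$ satisfy $e_j(R_j)-\nu_j\to0$ whenever $1\le R_j=O(1/\varepsilon_j)$.*

*Proof.* Suppose first that $\varepsilon_jR_j\to0$ and $|e_j(R_j)-\nu_j|\le2\beta$. After rescaling by $R_j^{-1}$ and rotating, $M_j\to\mathcal C_a$, and the two balls subconverge to the two sides of a hyperplane $L$.

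A generic line normal to $L$ meets the two planes of $\mathcal C_a$ in points $p$ and $q$. These are limits of distinct points of $M_j$ on a common ray from either center, by smooth convergence if $a>0$ and by Remark 2.3 if $a=0$. Admissibility gives $\frac12(p+q)\in L$. Thus $L=\{x_{n+1}=0\}$, which proves the claim in this case. In particular, it holds for $R_j=1$.

If the claim failed in general, then by continuity we could find $R_j=O(1/\varepsilon_j)$ with $|e_j(R_j)-\nu_j|=\delta\in(0,\beta)$. By slow variation $R_j\to\infty$, and dividing $R_j$ by a slowly diverging factor changes $e_j(R_j)$ only by $o(1)$. This contradicts the first case. ∎

The rest of this section is devoted to the following theorem.

**Theorem 5.4** (symmetry improvement). *There are $\varepsilon_0,\eta_0>0$ with the following significance. If $M$ is $\eta_0$-biplanar and $(\varepsilon,R)$-symmetric with $\varepsilon\le\varepsilon_0$ and $R\ge4$, then $M$ is $(\varepsilon/2,R/4)$-symmetric about some hyperplane.*

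Suppose towards a contradiction that there are counterexamples $M_j$ with $\eta_j,\varepsilon_j\to0$. Rescale to $R=1$, and choose coordinates in which $L_j=\{x_{n+1}=0\}$ and $o_j=0$. By Lemma 5.3 (alignment) we can assume $M_j\to\mathcal C_a$. The same holds for $R_j^{-1}M_j$ whenever $1\le R_j=O(1/\varepsilon_j)$, up to rotation about the vertical axis. We pass to subsequences without further mention.

### 5.2. The midpoint function

Let $P(x')=\ell(x')+\frac k2|x'|^2$, with $\ell$ affine and $k>0$. We say that balls $B_j$ *represent* $P$ if the lower parts of their boundaries are graphs of functions $v_j$ with $v_j/\varepsilon_j\to P$ locally smoothly. Then $\varepsilon_j\rho_j\to1/k$, and locally uniformly we have $z=\varepsilon_jP-x_{n+1}+o(\varepsilon_j)$ and
$$I_j(x)=\big(x'+2\varepsilon_jx_{n+1}\nabla P,\ -x_{n+1}+2\varepsilon_jP-\varepsilon_jkx_{n+1}^2\big)+o(\varepsilon_j).\tag{5.1}$$

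Let $|x'|_a^2=|x'|^2+a^2x_1^2$, and let $\Delta_a$ be the Laplacian of this metric. Set
$$\hat P=P+a^2\big(x_1\partial_1P-\tfrac k2x_1^2\big)=\hat\ell+\tfrac k2|x'|_a^2,\qquad\hat\ell=\ell+a^2x_1\partial_1\ell.$$
The map $\ell\mapsto\hat\ell$ is a bijection of the affine functions. We call $\hat P$ a *paraboloid of opening $k$*.

The given upper balls represent $P_0=1+\frac12|x'|^2$, and the lower balls are their mirror images. All statements about upper balls have counterparts for lower balls.

**Proposition 5.5** (midpoint function). *There is a measurable function $m$ on $\mathbb R^n$ with $|m|\le\hat P_0$ and the following properties.*

1. *If admissible balls represent $P$, then $m\le\hat P$ almost everywhere.*
2. *If in addition the balls are critical and their contact points converge to a point over $y$, then for all $r>0$,*
$$\big|\{m\ge\hat P-Ckr^2\}\cap D_r(y)\big|\ge cr^n,\tag{5.2}$$
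*where $c,C$ depend only on $n$ and $a$.*

*The same holds if the given balls represent $P_0=\frac12|x'|^2$ instead.*

*Proof.* If $a=0$, apply Proposition 3.2 (flat limits) with $h_j=\max(\varepsilon_j,\sup_{M_j\cap B_1}|x_{n+1}|)$. If $a>0$, let $\Gamma_j$ slowly exhaust $\{x_1\ne0\}$, so that over $\Gamma_j$ the hypersurface $M_j$ consists of two smooth graphs $u_j^\pm\to\pm a|x_1|$. Set
$$m_j=\frac{u_j^++u_j^-}{2\varepsilon_j}\quad\text{on }\Gamma_j.$$
We distinguish three cases:

- (I) $a>0$;
- (II) $a=0$ and $\varepsilon_j/h_j\to0$;
- (III) $a=0$ and $\varepsilon_j/h_j$ has a positive limit.

*Upper bound.* Let admissible balls represent $P$. Two distinct points of $M_j$ on a common ray satisfy $z(p)+z(q)\ge0$. If $a=0$, then Proposition 3.2(2) and Remark 2.3 therefore give
$$u_j^++u_j^-\le2\varepsilon_jP+o(h_j)\quad\text{on }\Gamma_j.$$
In case (III) this says $m_j\le P+o(1)$.

In case (II), using both given balls, we get $u^+=-u^-=:u$. By Proposition 3.2, $u$ is subharmonic and positive almost everywhere. After shrinking $\Gamma_j$, Allard's theorem shows that at scale $h_j$ around each point of $\Gamma_j$, the hypersurface $M_j$ consists of two separate graphs with slope $o(1)$.

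In cases (I) and (II), let $x$ be the lower point of $M_j$ over $x'\in\Gamma_j$. By (5.1), the signed height of $I_j(x)$ above the upper sheet is $2\varepsilon_j(\hat P-m_j)(x')+o(\varepsilon_j)$. By admissibility this is nonnegative.

Hence, in all cases, $m_j\le\hat P+o(1)$ and $|m_j|\le\hat P_0+o(1)$, locally uniformly on $\Gamma_j$. In cases (I) and (II) we also obtain
$$d(x)=2\varepsilon_j(1+a^2)^{-1/2}(\hat P-m_j)(x')+o(\varepsilon_j).\tag{5.3}$$

*Convergence.* We next show that $m_j$ converges locally in measure to a function $m$, which proves (1). In case (III) this follows from Proposition 3.2, and $m$ is harmonic. In case (I), $2\varepsilon_jm_j$ is a difference of two solutions of the minimal surface equation. So $m_j\to m$ smoothly on $\{x_1\ne0\}$, and $\Delta_am=0$ there.

In case (II), let admissible balls represent $P$, for example $P=P_0$. Fix $\lambda,\mu>0$, and define $G$ by (4.1) with the parameters $\lambda\varepsilon_jh_j^{-4/3}$ and $\mu\varepsilon_j$. Proposition 4.3 (subharmonicity) applies on compact sets, since $\varepsilon_j/h_j\to0$. The function $h_j^{-4/3}G$ is locally bounded on $M_j$ and vanishes on the upper sheet over $\Gamma_j$.

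On the lower sheet, $d_{t\varepsilon_j}=d+t\varepsilon_j+o(\varepsilon_j)$. By (5.3), the values of $h_j^{-4/3}G$ there are
$$W_j=w\big(u^{4/3},2(P-m_j)\big)+o(1),\qquad w(U,f)=\frac1\mu\int_\mu^{2\mu}\Big(U-U^{1-\gamma}\Big(\frac{f+t}\lambda\Big)^\gamma\Big)_+dt.$$
Extend $W_j$ by zero off $\Gamma_j$, and let $W$ be its weak limit.

By (2.2), $W_j(x')$ is at most the average of $W$ over $D_r(x')$ plus $Cr^2+o(1)$. Letting $r\to0$ gives $(W_j-W)_+\to0$ in $L^1_{\rm loc}$, and hence $W_j\to W$ in $L^1_{\rm loc}$. Now $w$ is strictly decreasing in $f$ where $f+\mu<\lambda U$, and $u>0$ almost everywhere. Taking a sequence $\lambda\to\infty$, we infer that $m_j$ converges locally in measure.

For later use, we also pass to the limit in the first inequality of (2.2). Since $w$ is convex in $f$, this gives
$$W=w\big(u^{4/3},2(P-m)\big),\qquad\Delta W\ge2nk\,\partial_fw(u^{4/3},0)\tag{5.4}$$
in the sense of distributions.

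*Contact.* To prove (2), apply Theorem 4.6 (quantitative Hopf lemma) with radius $r$. For large $j$, its first alternative can only occur in case (III). It then gives $m\ge P-Ckr^2$ on $D_{r/2}(y)$.

In the second alternative, we discard the points that do not lie over $\Gamma_j$. In cases (I) and (II), the remaining points lie on the lower sheet, and (5.3) gives $m_j\ge\hat P-Ckr^2-o(1)$ there.

In case (III), invert the nearest point of $N$ to such a point $x$. This gives a point of $M_j$ within distance $O(h_j)$ of $x$, with height at least
$$2\varepsilon_jP(x')-x_{n+1}-d(x)-o(\varepsilon_j).$$
This exceeds $x_{n+1}$ by at least $z(x)\ge r^2/\rho_j$. By Proposition 3.2(2), $x$ lies on the lower sheet, and $u_j^+(x')$ is at least the displayed height, up to $o(\varepsilon_j)$. Again $m_j\ge P-Ckr^2-o(1)$. Passing to the limit proves (5.2). ∎

**Proposition 5.6** (no contact at infinity). *Suppose balls $B_j$ represent $P$, with $k\ge2$. Then the concentric critical balls represent $P+b$ for some $b\in\mathbb R$, and their contact points $q_j$ are bounded.*

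*Proof.* By Proposition 5.5(1), balls representing $P-C$ are not admissible for $C$ large. Hence the critical radii exist and have the form $\rho_j-\varepsilon_jb_j$ with $b_j\ge-C$. Suppose towards a contradiction that
$$R_j=\max\big(|q_j|,(b_j)_+^{1/2}\big)\to\infty.$$
Lemma 5.2 (large scale contact), applied at scale $\rho_j$, gives $\varepsilon_jR_j\to0$.

Rescale by $R_j^{-1}$, and replace $\varepsilon_j$ by $\varepsilon_jR_j$. The given balls now represent $\frac12|x'|^2$, and the critical balls represent $b+\frac k2|x'|^2$ with $b\ge0$. The contact points converge to a point of $\mathcal C_a$ over some $y$, and either $b=1$ or $y\ne0$. Thus
$$b+\tfrac k2|y|_a^2>\tfrac12|y|_a^2.$$
For the midpoint function of the rescaled sequence, (5.2) with small $r$ then contradicts the bound $m\le\frac12|x'|_a^2$. ∎

### 5.3. Harmonicity

Let $m^*(y)=\operatorname{ess\,limsup}_{x'\to y}m(x')$. Propositions 5.5 and 5.6 yield the following touching property.

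> **(T)** Given a paraboloid of opening $k\ge2$, let $\hat P$ be its lowest vertical translate with $\hat P\ge m^*$. Then $P$ is represented by critical balls, and (5.2) holds at some point $y$ with $\hat P(y)=m^*(y)$.

**Proposition 5.7** (harmonicity). *We have $\Delta_am=0$ on $\mathbb R^n$.*

*Proof.* Only cases (I) and (II) remain. We will show that $m=m^*$ almost everywhere and that $m^*$ is subharmonic. Applying the same argument to the lower balls then gives the result.

Let $y_0$ be a Lebesgue point of $m$. Apply (T) with vertex $y_0$ and opening $A/r^2$, where $A$ is large and fixed. Since $|m|\le\hat P_0$, the touching point lies in $D_r(y_0)$ for small $r$. Moreover, $\hat P\ge m^*(y_0)$ everywhere. By (5.2) with radius $\delta r$, we have $m\ge m^*(y_0)-CA\delta^2$ on a subset of $D_{2r}(y_0)$ of measure at least $c(\delta r)^n$. Letting $r\to0$ and then $\delta\to0$ gives $m(y_0)=m^*(y_0)$.

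Suppose towards a contradiction that $m^*$ is not subharmonic. Then there are a quadratic polynomial $Q$ with $\Delta_aQ<0$ and a closed disc $D$ on which $m^*-Q$ has a strict maximum at the center. Consider the convex function
$$\Psi(p)=\max_{x'\in D}\big(m^*(x')-Q(x')+p\cdot x'\big).$$
Let $p$ be a small vector at which $\Psi$ is twice differentiable. The maximum is attained at the interior point $y=\nabla\Psi(p)$, where $Q_p=Q-p\cdot x'+\Psi(p)$ touches $m^*$ from above. A paraboloid $\hat P\ge Q_p$ of large opening that is tangent to $Q_p$ at $y$ lies above $m^*$ and touches it only at $y$. By (T), the estimate (5.2) holds at $y$.

We claim that $D^2\Psi(p)$ is nondegenerate. Suppose $v$ is a unit vector in its kernel. Almost every point $x'$ of the set in (5.2) satisfies
$$\Psi(p\pm Arv)\ge\Psi(p)-Ckr^2\pm Ar\,v\cdot x'.$$
Hence $|v\cdot(x'-y)|\le Ckr/A+o(r)$. For $A$ large this contradicts (5.2), and the claim follows.

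By the area formula, the preimage under $\nabla\Psi$ of a null set has measure zero near $p=0$. We can therefore choose $p$ such that $y_1\ne0$ in case (I), and $u(y)>0$ in case (II). Here $u$ is the upper semicontinuous representative. In case (I), $m$ is harmonic near $y$, which contradicts $\Delta_aQ<0$.

In case (II), let $U=u^{4/3}$. Since $u$ is subharmonic and locally bounded, $U(y+r\,\cdot)\to U(y)$ in $L^1_{\rm loc}$ as $r\to0$. Write $P-Q_p=\Pi(\cdot-y)$, where $\Pi\ge0$ is a quadratic form. We use (5.4) with $\mu=\Lambda r^2$ and $\lambda=4\mu/U(y)$. Then
$$W=U(y)\,\Phi\Big(\frac U{U(y)},\frac{2(P-m)}\mu\Big),\qquad\Phi(s,\tau)=\int_1^2\Big(s-s^{1-\gamma}\Big(\frac{\tau+t}4\Big)^\gamma\Big)_+dt.$$
By (5.2), the essential upper limit of $W$ at $y$ is at least $U(y)\Phi(1,0)$. Also, $P-m\ge\Pi(\cdot-y)$ near $y$.

Apply the mean value inequality for (5.4) on $D_r(y)$, and let $r\to0$. This gives
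$$\Phi(1,0)\le\frac1{|D_1|}\int_{D_1}\Phi\Big(1,\frac{2\Pi}\Lambda\Big)+\frac{nk}{(n+2)\Lambda}\,|\partial_\tau\Phi(1,0)|.$$
We have $\partial_\tau\Phi(1,0)<0$, and the average of $2\Pi$ over $D_1$ is $\Delta\Pi/(n+2)$. Letting $\Lambda\to\infty$, we obtain $\Delta\Pi\le nk=\Delta P$. Thus $\Delta Q\ge0$, a contradiction. ∎

*Proof of Theorem 5.4.* By Proposition 5.7 (harmonicity) and the bound $|m|\le1+\frac12|x'|_a^2$, the function $m$ is a polynomial of degree at most two. Hence $|m-\hat\ell|\le\frac12|x'|_a^2$ for some affine function $\ell$.

Let $L_j'$ be the graph of $\varepsilon_j\ell$. The upper balls in the definition of $(\varepsilon_j/2,\frac14)$-symmetry about $L_j'$ represent
$$P=\ell+\tfrac18+|x'|^2,$$
and $\hat P\ge m+\frac18$. By Proposition 5.6 (no contact at infinity) and (5.2), the concentric critical balls represent $P+b$ with $b\le-\frac18$. They are therefore larger, so our balls are admissible for large $j$.

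The same holds for the lower balls. The conditions on the position of $L_j'$ follow from Lemma 5.3 (alignment) and slow variation. This contradicts the choice of $M_j$ and proves the theorem. ∎

## 6. Reflection symmetry and applications

### 6.1. Exact symmetry

**Theorem 6.1** (biplanar hypersurfaces are symmetric). *For every $a\ge0$ there is an $\eta>0$ such that every $\eta$-biplanar tame minimal hypersurface satisfying (2.1) is a symmetric bigraph. The normal $e$ of its mirror satisfies $|e-e(R)|\le\beta$ for all $R\ge1$.*

*Proof.* By Lemma 5.2 (large scale contact), if $\eta$ is small then $M$ is $(\varepsilon_0,R)$-symmetric about $e(R)^\perp$ for every $R\ge1$. Start at $R=4^i$ and apply Theorem 5.4 (symmetry improvement) $i$ times. Then $M$ is $(2^{-i}\varepsilon_0,1)$-symmetric about some hyperplane $L_i$.

Along a subsequence, $L_i$ converges to a hyperplane $L$ with normal $e$. By Lemma 5.3 (alignment), for $\eta$ small we have $|e-e(R)|\le\beta$ for all $R\ge1$. In particular, $M\setminus B_1$ avoids a solid double cone around $\mathbb Re$.

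Every compact subset of $\mathbb R^{n+1}\setminus L$ is eventually covered by the two admissible balls. Hence $M\setminus L$ is smooth, and each of its components has a unit normal $\nu$ with $\nu\cdot e\ge0$. If this Jacobi field vanished somewhere, it would vanish identically on that component. The component would then contain a half-line in the direction $\pm e$, which is impossible. Thus the projection $M\setminus L\to L$ is a local diffeomorphism.

Almost every line normal to $L$ meets $M$ only at regular points, and transversely. Any two of these intersection points are limits of pairs on a common ray from the centers of the balls on either side. By admissibility, their midpoint lies on $L$. So there are at most two intersection points, and if there are two, they are mirror images.

Since $\mathcal H^{n-1}(\operatorname{sing}M)=0$, generic closed curves meet $M$ an even number of times. Closing up two lines inside the double cone shows that the parity of the number of intersection points does not depend on the line. By closeness to $\mathcal C_a$ and the area formula, a set of lines of positive measure meets $M$ twice.

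Hence almost every line either misses $M$ or meets it in a pair of mirror images. Such pairs are dense in $M$, so $M$ is symmetric. Finally, a local diffeomorphism whose fibers almost all have at most one point is injective. So both halves of $M$ are graphs. ∎

*Proof of Theorem 1.3.* At every large dyadic scale, choose an orthogonal map that brings $M$ close to $\mathcal C_a$. After composing with symmetries of $\mathcal C_a$, consecutive maps are close, and we can interpolate between them. Thus a rescaling of $M$ is $\eta$-biplanar, and Theorem 6.1 applies.

Every blowdown is then symmetric about $e^\perp$. Since $|e-e(R)|\le\beta$, the hyperplane $e^\perp$ is the support of the blowdown if $a=0$, and one of its two bisectors if $a>0$. In the latter case, we repeat the argument with the congruent cone $\mathcal C_{1/a}$, oriented so as to select the other bisector. ∎

### 6.2. Minimal hypersurfaces of the sphere

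*Proof of Theorem 1.4.* The cone over $\Sigma$ is tame and satisfies (2.1). Every pair of hyperplanes through the origin is congruent to $\mathcal C_a$ for some $a\in[0,1]$. By compactness of this interval, Theorem 6.1 applies once $\eta=\eta(n)$ is small. The mirror contains the vertex, since the vertex is singular. ∎

*Proof of Corollary 1.5.* Let $\Sigma_j\subset S^3$ have area at most $8\pi$ and genus tending to infinity. Let $V$ be a limit of the cones over $\Sigma_j$. By Theorem 1.4, it suffices to show that $V$ is a sum of two hyperplanes.

By [Wh], $V$ and its tangent cones are cycles mod two. A two-dimensional stationary cone with this property is the cone over a geodesic net with even valences. If its density is at most two, then either the net is a single great circle, or the net has a point of density two. In the second case the cone splits off a line. Its cross section then consists of four balanced rays, so the cone is a sum of two planes.

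Hence every point of $V$ other than the origin has density one or two. If all of them had density one, then $\Sigma_j$ would converge smoothly and have bounded genus. So some such point has density two, and $V$ splits off a line. By the previous paragraph, $V$ is a sum of two hyperplanes. ∎
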